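\documentclass[12pt]{amsart}

\usepackage{hyperref}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition} \newtheorem{definition}[theorem]{Definition}}
{\theoremstyle{remark} \newtheorem{remark}[theorem]{Remark}}

\newcommand{\tw}{\operatorname{tw}}
\newcommand{\g}{\mathfrak{g}}

\title[The complexity of the finite order knot invariants]{A complexity dichotomy for the finite order knot invariants through their weight systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every knot invariant of finite order $k$ is computable in polynomial time, but the exponents of the known algorithms grow with $k$. We prove that, under the standard hypotheses of complexity theory, this growth is unavoidable, already for the Taylor coefficients of the Jones polynomial. We also determine exactly which families of weight systems can be integrated with a bounded exponent, and we lower the general exponent from $\lceil k/2\rceil$ to $k/4+o(k)$.
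\end{abstract}

\maketitle

\section*{Notations} We write $[n]$ for $\{1,\hdots,n\}$ and $\tw(H)$ for the treewidth of a graph $H$. The cone $\widehat H$ is $H$ with one more vertex, adjacent to all the others. In a rooted tree or forest, a \textit{root path} consists of a vertex and all its ancestors. Knot invariants take rational values.

\section{Introduction}

\subsection{About the finite order invariants and their weight systems}

The general facts recalled here can be found in \cite{CDM}. A knot invariant extends to singular knots if each double point is read as a positive crossing minus a negative one. It has \textit{order} $k$ if it vanishes on the knots with $k+1$ double points. Its value on a knot with $k$ double points then depends only on the chord diagram of that knot, and this function of chord diagrams is its \textit{symbol}.

A \textit{Jacobi diagram} of degree $k$ is an oriented circle together with a \textit{dashed graph} on $2k$ vertices. Each vertex is either trivalent, with cyclically ordered edges, or univalent and placed on the circle (a \textit{leg}), and each component has a leg. The STU relation identifies a diagram in which a trivalent vertex is adjacent to a leg with the difference of the two diagrams where the other two edges of this vertex end on the circle, in the two possible orders. Let $\mathcal{A}_k$ be the span of the diagrams of degree $k$ modulo this relation. A \textit{weight system} of order $k$ will be a linear form on $\mathcal{A}_k$ that vanishes on the chord diagrams with an isolated chord.

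Every symbol is a weight system. Conversely, let $Z=\sum_k Z_k$ be the Kontsevich integral, taken modulo isolated chords and equal to $1$ on the unknot. Then a weight system $w$ of order $k$ is the symbol of its \textit{canonical invariant} $w\circ Z_k$.

The main examples come from a complex simple Lie algebra $\g$ and a nontrivial irreducible finite-dimensional module $V$. Their quantum invariant, with zero framing and normalized at the unknot, expands as
$$\sum_{k\geq 0} J_k^{\g,V}\hbar^k,$$
where $J_k^{\g,V}$ has order $k$. On a diagram of degree $k\geq2$ with a connected dashed graph, the symbol of $J_k^{\g,V}$ is obtained by placing the structure tensor of $\g$ at the trivalent vertices, contracting along the edges, and letting the legs act on $V$. For $\g=\mathrm{sl}_2$ and $V=\mathbb{C}^2$, the series is the Jones polynomial at $t=e^{\hbar}$.

For $\g=\mathrm{sl}_2$ and variable $V$, the invariant $J_k^{\g,V}$ is a polynomial in the value $x$ of the Casimir element. We denote its coefficient of $x$ by $J'_k$. Starting from the relations of Chmutov and Varchenko \cite{CV}, Bigeni~\cite{Bigeni} computed the symbol of $J'_k$ on $k\geq 2$ pairwise crossing chords. With his normalization it is, up to sign, a normalized median Genocchi number $1,2,7,38,\hdots$ Zakorko \cite{Zakorko} later determined the whole $\mathrm{sl}_2$ weight of these diagrams.

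\subsection{About the cost of computing these invariants}

Knots are given by diagrams, whose number of crossings is denoted by $n$. An invariant of order $k$ can be computed in $O(n^k)$ steps~\cite{BN}. D.~Bar-Natan, I.~Bar-Natan, Halacheva and Scherich \cite{BBHS} reduced this to $n^{\lceil k/2\rceil}$, up to logarithmic factors.

Some families of unbounded order are much cheaper. A single exponent suffices for all the coefficients of the Alexander polynomial. The same is true for the next term of the loop expansion of the colored Jones polynomial \cite{BV}, and for each coefficient polynomial $P_j(a)$ of the HOMFLY polynomial $\sum_j P_j(a)z^j$, by an algorithm of Vertigan~\cite{Przytycki}. These results leave the following question open.

\begin{problem}
\label{pb:main}
Is there a constant $c$ such that every finite order invariant can be computed in time $O(n^c)$? If not, which families admit such a constant, and is the family of the Taylor coefficients of the Jones polynomial one of them?
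\end{problem}

The whole Jones polynomial is $\#\mathrm{P}$-hard \cite{JVW}, but this is compatible with a running time such as $2^kn^2$ for its $k$-th coefficient. We know of no earlier lower bound, even a conditional one, that forces the exponent to grow.

We use the standard language of parameterized complexity. A problem with parameter $k$ is \textit{fixed-parameter tractable} if it can be solved in time $f(k)n^{O(1)}$ for some computable $f$. If a $\mathrm{W}[1]$-hard (respectively $\#\mathrm{W}[1]$-hard) problem had this property, so would the detection (respectively the counting) of $k$-cliques in graphs. The exponential time hypothesis (ETH) says that 3-SAT cannot be solved in time subexponential in the number of variables.

A \textit{constraint system} on a simple graph $H$ is an integer $q$ together with a relation $R_{uv}\subset[q]^2$ for each edge $uv$. A \textit{solution} is a map $a:V(H)\to[q]$ such that $(a(u),a(v))\in R_{uv}$ for all the edges. We rely on the following known results.

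\begin{theorem}
\label{theo:csp}
\begin{enumerate}
\item \cite{Marx,CCMM} Under ETH, there is $\alpha_0>0$ such that for no graph $H$ of treewidth $r\geq2$ can the existence of a solution of a constraint system on $H$ be decided in time $O(q^{\alpha_0r/\log r})$.
\item \cite{Grohe,DJ} Let $H$ range over a recursively enumerable class of unbounded treewidth, and take $H$ as the parameter. Then deciding whether there is a solution is $\mathrm{W}[1]$-hard, and counting the solutions is $\#\mathrm{W}[1]$-hard.
\end{enumerate}
\end{theorem}

\subsection{The width of a weight system}

\begin{definition}
For a Jacobi diagram $\Gamma$, let $\Gamma^\bullet$ be the connected graph obtained by shrinking the circle to one vertex $o$. The \textit{width} of a nonzero weight system $w$ is the largest value of $\tw(H)$ such that $\widehat H$ is a minor of $\Gamma^\bullet$ for some $\Gamma$ with $w(\Gamma)\neq0$.
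\end{definition}

\begin{remark}
\label{rem:carry}
Say that $\Gamma$ \textit{carries} $H$ if the vertices of $\Gamma^\bullet$ can be partitioned into connected sets $B_0\ni o$ and $B_u$, $u\in V(H)$, such that each $B_u$ is adjacent to $B_0$, and to $B_v$ whenever $uv$ is an edge of $H$. If $\widehat H$ is a minor of $\Gamma^\bullet$, then $\Gamma$ carries $H$ or $H$ minus one vertex. Indeed, as $\Gamma^\bullet$ is connected, the branch sets of the minor can be enlarged to a partition, and the one containing $o$ can be merged with that of the cone vertex.
\end{remark}

For example, suppose that $w(\Gamma)=0$ as soon as a component of the dashed graph has more than $\ell$ independent cycles. Then Remark~\ref{rem:carry} shows that $w$ has width at most $\ell+2$. This covers the Alexander polynomial and each fixed term of the loop expansion. Suppose instead that $w(\Gamma)=0$ unless $\Gamma^\bullet$ has Euler genus at most $g$. Then $w$ has width at most $2g+2$, by Lemma~\ref{lem:surface} below applied to a cone. This covers each fixed $P_j(a)$.

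\subsection{How the width governs the complexity}

Our main result answers Problem \ref{pb:main} in terms of the width.

\begin{theorem}
\label{theo:main}
There exist constants $\alpha>0$, $r_0$ and a function $\kappa$ with the following properties.
\begin{enumerate}
\item The canonical invariant of a weight system $w$ of width $r$ can be computed in time $f(w)\,n^{\kappa(r)}$, by one algorithm for all $w$, with $f$ computable.
\item Under ETH, no invariant whose symbol has width $r\geq r_0$ can be computed in time $O(n^{\alpha r/\log r})$.
\item Let $(v_i)$ be a sequence of finite order invariants whose symbols are computable from $i$ and have unbounded width. Then computing $v_i(K)$, with parameter $i$, is $\#\mathrm{W}[1]$-hard under Turing reductions.
\end{enumerate}
\end{theorem}

Thus, unless counting cliques is fixed-parameter tractable, a computable sequence of weight systems integrates to a fixed-parameter tractable sequence of invariants if and only if its widths are bounded. All the quantum invariants above fall on the hard side.

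\begin{theorem}
\label{theo:jones}
There exist $\beta,\gamma>0$ with the following properties. Let $(v_k)$ be one of the sequences $(J_k^{\g,V})$ or $(J'_k)$.
\begin{enumerate}
\item For all large $k$, the symbol of $v_k$ has width at least $\beta k$.
\item Computing $v_k(K)$, with parameter $k$, is $\#\mathrm{W}[1]$-hard. Under ETH, for each large $k$, it cannot be done in time $O(n^{\gamma k/\log k})$.
\item Given two knots, it is $\mathrm{W}[1]$-hard to decide whether their Jones polynomials differ modulo $(t-1)^{k+1}$, and also to decide whether some invariant of order $k$ separates them.
\end{enumerate}
\end{theorem}

The exponent $\gamma k/\log k$ is optimal up to a logarithmic factor. On the side of the algorithms, we halve the exponent of \cite{BBHS} for large $k$.

\begin{theorem}
\label{theo:quarter}
For all $\varepsilon>0$ there is a constant $c_\varepsilon$ such that every invariant of order $k$ can be computed in time $O(n^{(1/4+\varepsilon)k+c_\varepsilon})$.
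\end{theorem}

The lower bounds use differences that resemble those of \cite{Bigeni}. There, one end of a chord slides through a fixed configuration. The differences of consecutive weights form a polynomial Kreweras triangle, and unwanted terms cancel in pairs. We apply STU differences to many parallel copies of a configuration at once. Suppose that two ends are chosen in the copies $a$ and $b$. Sliding one past the other inside every copy then changes nothing unless $a=b$, so that the difference tests the equality of two variables. Iterating this test encodes a constraint system in a knot. As in \cite{Bigeni}, the Chmutov--Varchenko relation then gives access to the coefficient of $x$, which we only need to be nonzero.

The closest results in complexity theory concern permutation patterns \cite{BKM} and linear combinations of subgraph counts \cite{CDMarx}. The proof of Theorem \ref{theo:quarter} adapts an algorithm of Berendsohn, Kozma and Marx \cite{BKM}. In the proof of Theorem \ref{theo:main}(1), we take dyadic intervals from \cite{BBHS}, Campbell--Hausdorff trees from \cite{BGRT}, and the treatment of surfaces and vortices from \cite{Eppstein,DMW}.

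Theorems \ref{theo:main}, \ref{theo:jones} and \ref{theo:quarter} are proved in Sections \ref{sec:main}, \ref{sec:jones} and \ref{sec:quarter}. Section \ref{sec:open} lists the questions that remain.

\section{Proof of Theorem \ref{theo:main}}
\label{sec:main}

We start with the lower bounds.

\begin{lemma}
\label{lem:encoding}
Let $\Gamma$ be a Jacobi diagram of degree $k$ that carries $H$. Consider a constraint system on $H$, with domain $[q]$ and $S$ solutions. In time $f(k)q^{O(1)}$, one can construct at most $8^k$ knot diagrams $K_j$, each with at most $2k^2q^4$ crossings, and signs $\sigma_j$, such that $\sum_j\sigma_jK_j$ is a signed sum of singular knots with $k$ double points whose signed chord diagrams add up to $S\,\Gamma$ in $\mathcal{A}_k$. In particular,
\begin{equation}
\label{eq:encoding}
\sum_j\sigma_j\,v(K_j)=S\,w(\Gamma)
\end{equation}
for every invariant $v$ of order $k$ with symbol $w$.
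\end{lemma}

\begin{proof}
Take a spanning tree of each part of the partition of Remark~\ref{rem:carry}, and one edge from each $B_u$ to $B_0$. This gives a spanning tree $T$ of $\Gamma^\bullet$, which we root at $o$. If $\Gamma$ has $m$ trivalent vertices, then $\Gamma^\bullet$ has $m+1$ vertices and $m+k$ edges. Hence exactly $k$ edges $e_1,\hdots,e_k$ lie outside $T$. For each edge $uv$ of $H$, we select one of them that joins $B_u$ to $B_v$.

Cut each $e_i$ into two \textit{ends}. The dashed graph becomes a collection of binary trees attached to the circle, whose leaves are the $2k$ ends. Let $\epsilon\in\{\pm1\}^m$ prescribe an order of the two branches at each trivalent vertex. It orders the ends along the circle, and so defines a chord diagram $\mathcal{D}_\epsilon$. Repeated use of the STU relation gives
\begin{equation}
\label{eq:stu}
\Gamma=\sum_\epsilon \operatorname{sgn}(\epsilon)\,\mathcal{D}_\epsilon,
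\end{equation}
where $\operatorname{sgn}(\epsilon)$ is the product of the entries of $\epsilon$. For $u\in V(H)$, the set $B_u$ consists of one vertex and all its descendants in $T$. The ends incident to $B_u$ therefore form a nonempty interval $E_u$ in every $\mathcal{D}_\epsilon$.

We now enlarge $\mathcal{D}_\epsilon$ to a chord diagram $\mathcal{D}_\epsilon^+$. Regard each end as a short arc, and replace each interval $E_u$ by $q$ consecutive copies of itself, numbered from $1$ to $q$. The other ends keep a single copy. Join each copy of one end of $e_i$ to each copy of the other end by a chord of color $i$, with one exception: if $e_i$ was selected for $uv$, the copy $a$ in $E_u$ and the copy $b$ in $E_v$ are joined only when $(a,b)\in R_{uv}$. The chords that end on the same short arc have the same color, and we order them arbitrarily.

Choosing one chord of each color amounts to choosing a map $a:\bigcup_uE_u\to[q]$ that satisfies the relations on the selected edges. The set of these maps does not depend on $\epsilon$. Let $\mathcal{D}_{\epsilon,a}$ be the subdiagram formed by the chosen chords.

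If $a$ is constant on each $E_u$, then it corresponds to a solution of the system, and $\mathcal{D}_{\epsilon,a}=\mathcal{D}_\epsilon$. Otherwise, let $E_u$ be an interval where $a$ is not constant. Among the vertices of $B_u$ below which $a$ is not constant, choose one, $y$, farthest from $o$. On the two branches of $y$, the map $a$ takes two different constant values. Changing the sign $\epsilon_y$ only affects the relative order of an end of one branch and an end of the other. In $\mathcal{D}_{\epsilon,a}$, two such ends lie in different copies of $E_u$, so their order does not depend on $\epsilon$. Thus the terms of $\sum_\epsilon\operatorname{sgn}(\epsilon)\mathcal{D}_{\epsilon,a}$ cancel in pairs. With Formula (\ref{eq:stu}), we get
\begin{equation}
\label{eq:count}
\sum_\epsilon\operatorname{sgn}(\epsilon)\sum_a\mathcal{D}_{\epsilon,a}=S\,\Gamma.
\end{equation}

It remains to pass to knots. The diagram $\mathcal{D}^+_\epsilon$ has $M\leq kq^2$ chords. Draw its circle as a horizontal segment closed up from below, and its chords as half-circles above the segment. Along each chord, push a thin finger of the segment from the left end until it just crosses the segment at the right end. One of the two intersections at the tip is declared a double point. Every other intersection is made a crossing in an arbitrary way. This singular knot has chord diagram $\mathcal{D}^+_\epsilon$, and at most $2M+4\binom M2=2M^2$ crossings and double points.

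For $I\subset[k]$, let $K_{\epsilon,I}$ be the knot obtained by resolving the double points positively if their color is in $I$, and negatively otherwise. For a single color, the all-positive resolution minus the all-negative one telescopes into a sum in which each double point of this color stays singular in exactly one term, the others being resolved. Doing this for all the colors, we see that $\sum_I(-1)^{k-|I|}K_{\epsilon,I}$ is a sum of singular knots, one for each $a$, with chord diagrams $\mathcal{D}_{\epsilon,a}$. By Formula (\ref{eq:count}), the $2^{m+k}\leq8^k$ knots $K_{\epsilon,I}$ with the signs $\operatorname{sgn}(\epsilon)(-1)^{k-|I|}$ have the required property.
\end{proof}

Let $v$ be an invariant whose symbol $w$ has width $r$. By Remark~\ref{rem:carry}, some $\Gamma$ with $w(\Gamma)\neq0$ carries a graph $H$ with $\tw(H)\geq r-1$. If $v$ is computable in time $O(n^c)$, then Formula (\ref{eq:encoding}) counts the solutions of the systems on $H$ in time $O(q^{4c+c_0})$, where $c_0$ is an absolute constant. So Theorem \ref{theo:csp}(1) gives Theorem \ref{theo:main}(2).

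Next, let $w_i$ be the symbols of a sequence as in Theorem \ref{theo:main}(3). The graphs $H$ carried by some $\Gamma$ with $w_i(\Gamma)\neq0$ for some $i$ form a recursively enumerable class of unbounded treewidth. Given $H$ in this class, we find $i$ and $\Gamma$ by enumeration and apply Formula (\ref{eq:encoding}). So Theorem \ref{theo:csp}(2) gives Theorem \ref{theo:main}(3).

We turn to the algorithm. The first step writes $Z_k$ as a combination of Jacobi diagrams in which the coefficient of each diagram is a state sum on that same diagram.

\begin{lemma}
\label{lem:expansion}
From $k$, one can compute a finite list of rational numbers $c_j$ and Jacobi diagrams $\Gamma_j$, with a subdivision $G_j$ of $\Gamma_j^\bullet$ and a spanning tree $T_j$ of $G_j$ rooted at $o$, such that the following holds. For every knot diagram $K$ with $n$ crossings, there is $N=n^{O(1)}$ such that
\begin{equation}
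\label{eq:expansion}
Z_k(K)=\sum_jc_jS_j\,\Gamma_j,\qquad S_j=\sum_\lambda\ \prod_{e=yy'\in E(G_j)}F_e(\lambda(y),\lambda(y')).
\end{equation}
Here $\lambda$ gives each vertex of $G_j$ one of $O(N)$ labels, and the functions $F_e$ take values in $\{0,\pm1\}$ and are computable from $K$ in polynomial time. Moreover, for each root path of $T_j$, one can list at most $N(1+\log_2N)^{2k}$ labellings of this path that include the restrictions of all the $\lambda$ with a nonzero product.
\end{lemma}

\begin{proof}
We use the combinatorial formula for $Z$ with a rational associator (see \cite{LM} and \cite[Chapter 10]{CDM}). Cut $K$ into polynomially many elementary tangles, and parenthesize the strands from the left. Then $Z(K)$ is obtained by inserting group-like factors in $n^{O(1)}$ horizontal slices. Up to reversing strands and replacing a strand by parallel ones, these factors belong to a fixed finite set, computable up to any degree. It consists of the exponentials of $\pm\frac12$ times a chord, the associator and its inverse, and the corrections for the extrema and the normalization.

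Call \textit{site} a strand of a slice. Number the sites from $1$ to $N$ along the knot, adding empty sites so that $N$ is a power of $2$.

Averaging over the orders of the legs on each strand is a coalgebra isomorphism, from the unitrivalent graphs with legs colored by the strands to the diagrams on these strands. Each factor is therefore the image of the exponential, for the disjoint union, of a series of connected graphs. We call these graphs \textit{pieces}. Reversing or multiplying strands replaces a color by a signed sum of colors, independently at each leg.

Consequently $Z_k(K)$ is a linear combination, with coefficients independent of $K$, of finitely many sums of the following kind. A disjoint union of pieces is fixed, and we sum over the assignments of a site $s(y)$ to each leg $y$. The legs of a piece must lie in one slice, and each leg contributes a factor $\eta_y(s(y))\in\{0,\pm1\}$. The legs are put on the circle in the order of their sites, and we average over the orders inside each site.

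Regard the legs as noncommuting letters, and let $X_s$ be the sum of the legs assigned to the site $s$. The averaged word read along the circle is the multilinear part of $e^{X_1}\cdots e^{X_N}$. For a dyadic interval $I\subset[N]$, with left half $I'$ and right half $I''$, let $Y_I$ be the logarithm of the ordered product $\prod_{s\in I}e^{X_s}$. Write the Campbell--Hausdorff series as
$$\log(e^Ae^B)=A+B+\sum_\mu b_\mu\,\mu(A,B),$$
where $\mu$ runs over Lie monomials of degree at least $2$. By induction on $|I|$,
\begin{equation}
\label{eq:bch}
Y_I=\sum_{s\in I}X_s+\sum_{J}\sum_\mu b_\mu\,\mu(Y_{J'},Y_{J''}),
\end{equation}
where $J$ runs over the dyadic subintervals of $I$ with $|J|\geq2$.

Expand the multilinear part of $\exp Y_{[N]}$ by repeated use of Formula~(\ref{eq:bch}). A term consists of an ordered forest of nested monomials $\mu$, whose leaves are the legs, and of a dyadic interval for each monomial. The only condition is that whatever is substituted for a letter $A$ (respectively $B$) of a monomial with interval $J$ has its interval or its site inside $J'$ (respectively $J''$). The coefficient of the term does not depend on the intervals. By the STU relation, each bracket is a trivalent vertex. So the pieces and the forest form a Jacobi diagram $\Gamma_j$ of degree $k$, which depends neither on the sites nor on the intervals. There are finitely many choices of pieces and forests, and we index them by $j$.

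Let $G_j$ be $\Gamma_j^\bullet$ with a bivalent vertex, a \textit{junction}, at each point where a leg of a piece meets a leaf of the forest. We label a junction by its site, a trivalent vertex of a piece by the slice of that piece, and a bracket by the interval of its monomial. The vertex $o$ has a fixed label. All the conditions above now concern adjacent vertices: equal slices inside a piece, equal intervals inside a monomial, and inclusion in a half at a substitution. After absorbing each $\eta_y$ into an edge at its junction, we obtain Formula (\ref{eq:expansion}).

The forest and $o$ form a tree that contains all the junctions. Extend it to a spanning tree $T_j$. A root path of $T_j$ passes through some brackets, then through at most one junction, and then through trivalent vertices of one piece. When the product is nonzero, the intervals along the path are nested. They contain a common site $s$, which we take to be the site of the junction if there is one. All the labels of the path are then determined by $s$ and by the lengths of at most $2k$ dyadic intervals.
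\end{proof}

Lemma \ref{lem:expansion} says that a whole root path costs hardly more than a single vertex. Accordingly, given a graph with a rooted spanning tree or forest, we call \textit{$p$-decomposition} a tree decomposition in which each bag is contained in a union of $p$ root paths. The next lemma is the construction of \cite{Eppstein,DMW}. It is applied there to breadth-first trees, so we recall why it holds for any tree.

\begin{lemma}
\label{lem:surface}
A connected graph of Euler genus $g$, with any rooted spanning tree $T$, has a $(2g+3)$-decomposition.
\end{lemma}

\begin{proof}
Take a cellular embedding of Euler genus $g$. Triangulate each face from a new central vertex, which is added to $T$ as a leaf and deleted at the end. The edges outside $T$ are dual to a connected spanning subgraph of the dual graph. Choose a spanning tree $T^*$ of this subgraph. By Euler's formula, exactly $g$ edges are neither in $T$ nor dual to an edge of $T^*$. Define the bag of a face as the union of the root paths of its three corners and of the endpoints of these $g$ edges.

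Every edge lies in a bag. Let $y$ be a vertex that is not in every bag, and let $T_y$ be the subtree formed by $y$ and its descendants. None of the $g$ edges meets $T_y$, and $y$ belongs to the bags of the faces that meet $T_y$. Walk around $T_y$, from one side of the parent edge of $y$ to the other. This walk visits exactly these faces, and it crosses only edges dual to $T^*$. So these faces form a subtree of $T^*$.
\end{proof}

We say that a graph is \textit{strongly $c$-almost embeddable} if, after deleting at most $c$ \textit{apices}, it is a union $Q_0\cup Q_1\cup\hdots\cup Q_l$, with $l\leq c$, where:
\begin{itemize}
\item $Q_0$ is embedded in a surface of Euler genus at most $c$, avoiding the interiors of $l$ disjoint discs;
\item the \textit{vortices} $Q_1,\hdots,Q_l$ are disjoint, and $Q_i$ meets $Q_0$ in the \textit{boundary vertices} $x_1,x_2,\hdots$ that lie in this order around the $i$-th disc;
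\item $Q_i$ has a path decomposition $(C_{x_1},C_{x_2},\hdots)$ of width at most $c$, with $x_h\in C_{x_h}$ for all $h$;
\item the apices are adjacent only to apices and to vertices of the vortices.
\end{itemize}

\begin{lemma}[Dvo\v r\'ak and Thomas \cite{DT}, see also \cite{DJMMUW}]
\label{lem:structure}
For every planar graph $H$ there is a constant $c$ such that every graph without an $\widehat H$ minor is obtained by clique-sums of strongly $c$-almost embeddable graphs.
\end{lemma}

\begin{lemma}
\label{lem:apex}
For every planar graph $H$ there is a constant $p$ such that every connected graph $G$ without an $\widehat H$ minor, with any rooted spanning tree $T$, has a $p$-decomposition.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:structure}, $G$ has a tree decomposition of the following kind. Each bag is the vertex set of a strongly $c$-almost embeddable graph $Q$ that contains the edges of $G$ inside the bag, and the intersections with the neighbouring bags are cliques of $Q$. The subgraphs of $Q$ have bounded average degree, so its cliques have at most $b=b(c)$ vertices. Root this decomposition at a bag that contains the root $o$ of $T$.

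Fix $Q$, and define the parent of a vertex of $Q$ as its nearest proper $T$-ancestor in $Q$. A path of $G$ that leaves the bag and returns to it does so through one of the cliques above. So each vertex is adjacent in $Q$ to its parent, and we get a rooted spanning forest $F$ of $Q$. Either $o$ is its only root, or all its roots lie in the clique shared with the parent bag. Thus $F$ has at most $b$ roots. Each root path of $F$ is contained in a root path of $T$.

Every clique lies in a bag of any tree decomposition, so decompositions of the graphs $Q$ can be joined into a decomposition of $G$. It is therefore enough to find a $p$-decomposition of $Q$ with respect to $F$.

In the $i$-th disc, add to $Q_0$ the path $x_1x_2\cdots$ and a vertex $z_i$ adjacent to all the $x_h$. Then add a vertex $z$, adjacent to the $z_i$ and to those roots of $F$ that are non-boundary vertices of $Q_0$. The resulting graph $Q'$ has Euler genus at most $g=c+2(b+c)$. We give it a spanning tree rooted at $z$. The parent of each neighbour of $z$ is $z$, and the parent of a boundary vertex is the corresponding $z_i$. Every other vertex keeps its parent in $F$, which is possible because all its edges in $Q$ belong to $Q_0$.

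Apply Lemma \ref{lem:surface} to $Q'$. In each bag, add the set $C_x$ for every boundary vertex $x$ it contains, add all the apices, and delete $z$ and the $z_i$. The boundary vertices $x$ such that $C_x$ contains a given vertex of a vortex form a path of $Q'$. Hence the result is a tree decomposition of $Q$. A root path of $Q'$ contains at most one boundary vertex, and its part in $Q$ lies in a root path of $F$. Since any single vertex lies in a root path of $F$, we can take $p=(2g+3)(c+2)+c$.
\end{proof}

Now let $w$ have order $k$ and width $r$, and apply $w$ to Formula (\ref{eq:expansion}). We only need the $S_j$ for which $w(\Gamma_j)\neq0$. Let $H$ be the square grid with $r+3$ vertices on a side, so that $\tw(H)>r$. Then $\widehat H$ is not a minor of $\Gamma_j^\bullet$. As it has minimum degree at least $3$, it is not a minor of the subdivision $G_j$ either. By Lemma \ref{lem:apex}, the pair $(G_j,T_j)$ has a $p$-decomposition with $p$ bounded in terms of $r$. One with the least $p$ is found by exhaustive search, in a time that depends only on $k$.

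By Lemma \ref{lem:expansion}, each bag has a list of at most $N^p(1+\log_2N)^{2kp}$ relevant labellings. This number is at most $N^{p+1}$ times a function of $k$ and $p$. The usual dynamic programming over a tree decomposition, restricted to these lists, computes $S_j$ in a time polynomial in their lengths. Since $N=n^{O(1)}$, this gives Theorem \ref{theo:main}(1) and completes the proof of Theorem \ref{theo:main}.

\section{Proof of Theorem \ref{theo:jones}}
\label{sec:jones}

\begin{lemma}
\label{lem:nonzero}
Let $X$ be a connected loopless cubic graph with $m$ vertices, and let $k\geq4m+1$. There is a Jacobi diagram $\Gamma$ of degree $k$, with two legs and a connected dashed graph, such that $X$ is a minor of $\Gamma^\bullet$ and such that, for every simple $\g$, the weight of $\Gamma$ is a nonzero multiple of the Casimir element.
\end{lemma}

\begin{proof}
Attach two pendant edges to the interior of each edge of $X$. Contracting the structure tensors of this graph gives a multilinear form $\tau$ in $3m$ vectors of $\g$. We first show that $\tau\neq0$.

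Let $\mathcal{O}$ be the orbit of a highest root vector under the adjoint group. With a suitable scaling of the invariant form,
\begin{equation}
\label{eq:extremal}
[e,[e,z]]=-2(e,z)\,e
\end{equation}
for all $e\in\mathcal{O}$ and $z\in\g$. For a highest root vector this is read from the root space decomposition, and the general case follows by invariance. For $\mathrm{sl}_2$, it is the case of an isotropic vector $a=b$ in the identity behind the Chmutov--Varchenko relations, which says that $[a,[b,z]]$ is a fixed multiple of $(a,z)b-(a,b)z$.

For each edge $i$ of $X$, put the same vector $e_i\in\mathcal{O}$ on its two pendant edges. By Formula (\ref{eq:extremal}), the value of $\tau$ is a nonzero constant times
$$\prod([e_i,e_{i'}],e_{i''}),$$
where the product runs over the vertices of $X$ and $i,i',i''$ are the three edges at the vertex. No factor vanishes identically, because $\mathcal{O}$ spans $\g$. The variety $\mathcal{O}^{E(X)}$ is irreducible, so the product does not vanish identically either. Hence $\tau\neq0$.

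Now glue two copies of the graph along the corresponding pendant edges. This gives a cubic graph $Y$ with $8m$ vertices. In an orthonormal basis of the compact real form of $\g$, the coordinates of $\tau$ are real. Up to a nonzero normalization, the weight of $Y$ is the sum of their squares, so it is not zero.

Cut one of the glued edges and attach its two halves to a circle. We obtain a diagram of degree $4m+1$, whose dashed graph is connected and contains a subdivision of $X$. Its two legs define an invariant element of $\g\otimes\g$ whose contraction is the weight of $Y$. This element is therefore a nonzero multiple of the Casimir tensor. Finally, inserting a bubble in an edge raises the degree by one and preserves the minor. It multiplies the weight by a nonzero constant, because the Killing form is nondegenerate.
\end{proof}

There is $\delta>0$ such that, for all large even $s$, some connected cubic graph $H$ with $s$ vertices has $\tw(H)\geq\delta s$. Indeed, expanders have linear treewidth \cite{GM}. In $\widehat H$, replace each vertex of degree $d>3$ by a tree with $d-2$ trivalent vertices. We get a cubic graph $X$ with $3s-2$ vertices, of which $\widehat H$ is a minor.

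Given a large $k$, let $s$ be the largest even integer with $12s\leq k$, and let $\Gamma$ be the diagram of Lemma \ref{lem:nonzero}. The symbol of $J'_k$ does not vanish on $\Gamma$. Neither does that of $J_k^{\g,V}$, since the Casimir element acts on $V$ by a nonzero scalar. Both symbols thus have width at least $\delta s$, which is Theorem~\ref{theo:jones}(1). Part (2) then follows from Theorem \ref{theo:main}.

For part (3), let $\Gamma$ be any diagram of degree $k\geq2$ with a connected dashed graph and a nonzero weight for the Jones polynomial. By the above and Remark \ref{rem:carry}, the graphs carried by such diagrams form a recursively enumerable class of unbounded treewidth. Apply Lemma~\ref{lem:encoding} to a constraint system on one of them, and let $K_\pm$ be the connected sum of the knots $K_j$ with $\sigma_j=\pm1$.

Let $\pi$ be the projection of the Hopf algebra of diagrams onto its primitive elements. It is linear, it preserves the degree, and it fixes $\Gamma$. Since $Z$ is multiplicative and group-like, we have $\pi(Z(K))=\log Z(K)$ and
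$$\log Z(K_+)-\log Z(K_-)=\pi\Big(\sum_j\sigma_jZ(K_j)\Big)=S\,\Gamma+(\text{degree}>k).$$
It follows that $Z(K_+)-Z(K_-)=S\,\Gamma$ up to degree $k$. If $S=0$, all the invariants of order $k$ agree on $K_+$ and $K_-$. If $S\neq0$, the $k$-th coefficients of their Jones polynomials differ. Theorem \ref{theo:csp}(2) now gives both statements of part (3).

\section{Proof of Theorem \ref{theo:quarter}}
\label{sec:quarter}

The Gauss diagram of a based knot diagram consists of $n$ signed arrows whose endpoints fill $[2n]$. By Goussarov's theorem \cite{GPV}, an invariant of order $k$ is a linear combination of the numbers of occurrences of fixed patterns with at most $k$ arrows. It is therefore enough to count the occurrences of one pattern with $k$ arrows. These are the increasing maps $[2k]\to[2n]$ that send each arrow to an arrow with the same sign and direction.

Cut $[2n]$ into $O(n^{1/4})$ segments of length $O(n^{3/4})$. An occurrence partitions $[2k]$ into \textit{blocks}, the maximal intervals that are sent into a single segment. We treat each of the fewer than $4^k$ partitions separately. Mark all the blocks of size at least $2$. In each maximal run of blocks of size $1$, mark the second, the fourth, and so on. No two unmarked blocks are then adjacent.

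Enumerate the increasing assignments of segments to the marked blocks. If there are $m$ marked blocks, there are $O(n^{m/4})$ assignments. Once one is fixed, the order condition on an unmarked endpoint says only that its segment lies strictly between those of the neighbouring blocks. If the other end of its arrow is marked, the position of that end determines it, and we eliminate it. If both ends are unmarked, the arrow contributes an independent factor, which is found by scanning the $n$ arrows.

What remains is a constraint system on the marked endpoints, with domains of size $O(n^{3/4})$. Its edges are the arrows and the pairs of consecutive endpoints inside a block. Its graph has maximum degree at most $3$, and at most
$$d=\sum_{|B|\geq2}(|B|-2)$$
vertices of degree $3$, where $B$ runs over the blocks.

Fomin and H\o ie \cite{FH} proved that a graph of maximum degree $3$ with at most $d$ vertices has pathwidth at most $(1/6+\varepsilon)d+O_\varepsilon(1)$. Deleting the vertices of degree at most $1$ and suppressing those of degree $2$ does not change a treewidth larger than $2$. So the same bound holds for the treewidth of our graph. Counting the solutions by dynamic programming, we obtain the total exponent
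$$\frac m4+\frac34\Big(\frac16+\varepsilon\Big)d+O_\varepsilon(1).$$
A block $B$ with $|B|\geq2$ contributes $1/4+(|B|-2)/8=|B|/8$ to $m/4+d/8$. The blocks of size $1$ contribute at most $1/8$ each on average. Hence $m/4+d/8\leq k/4$. As $d\leq2k$, Theorem \ref{theo:quarter} follows after rescaling $\varepsilon$.

\section{Open problems}
\label{sec:open}

Under ETH, the best exponent for the $k$-th coefficient of the Jones polynomial lies between $\gamma k/\log k$ and $k/4+o(k)$. We have not closed this gap. Section \ref{sec:jones} reduces counting on cubic graphs with about $k/12$ vertices to this coefficient. Conversely, Gauss diagram formulas reduce the coefficient to counting on graphs of maximum degree $3$ with at most $2k$ vertices. Removing the logarithm is therefore the counting version, for cubic graphs, of the question raised by Marx in \cite{Marx}.

The function $\kappa$ of Theorem \ref{theo:main} depends on the constants of Lemma \ref{lem:structure}, and we have no good estimate for it.

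\begin{problem}
Can the canonical invariant of a weight system of width $r$ be computed in time $n^{O(r)}$?
\end{problem}

Finally, our reduction produces knots with no particular geometric structure. We do not know whether Theorem \ref{theo:jones}(2) remains true for alternating diagrams.

\begin{thebibliography}{99}

\bibitem{BN}
D. Bar-Natan. ``Polynomial invariants are polynomial''. In: \textit{Math. Res. Lett.} 2 (1995), pp. 239--246.

\bibitem{BBHS}
D. Bar-Natan, I. Bar-Natan, I. Halacheva and N. Scherich. \textit{Computing finite type invariants efficiently}. 2024. eprint: arXiv:2408.15942.

\bibitem{BGRT}
D. Bar-Natan, S. Garoufalidis, L. Rozansky and D. Thurston. ``The \AA rhus integral of rational homology 3-spheres II''. In: \textit{Selecta Math.} 8 (2002), pp. 341--371.

\bibitem{BV}
D. Bar-Natan and R. van der Veen. ``A polynomial time knot polynomial''. In: \textit{Proc. Amer. Math. Soc.} 147 (2019), pp. 377--397.

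\bibitem{BKM}
B. A. Berendsohn, L. Kozma and D. Marx. ``Finding and counting permutations via CSPs''. In: \textit{Algorithmica} 83 (2021), pp. 2552--2577.

\bibitem{Bigeni}
A. Bigeni. \textit{A generalization of the Kreweras triangle through the universal $\mathrm{sl}_2$ weight system}. arXiv preprint, December 2017.

\bibitem{CDM}
S. Chmutov, S. Duzhin and J. Mostovoy. \textit{Introduction to Vassiliev knot invariants}. Cambridge University Press, 2012.

\bibitem{CV}
S. Chmutov and A. Varchenko. ``Remarks on the Vassiliev knot invariants coming from $\mathrm{sl}_2$''. In: \textit{Topology} 36 (1997), pp. 153--178.

\bibitem{CCMM}
V. Cohen-Addad, \'E. Colin de Verdi\`ere, D. Marx and A. de Mesmay. ``Almost tight lower bounds for hard cutting problems in embedded graphs''. In: \textit{J. ACM} 68.4 (2021).

\bibitem{CDMarx}
R. Curticapean, H. Dell and D. Marx. ``Homomorphisms are a good basis for counting small subgraphs''. In: \textit{Proc. STOC} (2017), pp. 210--223.

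\bibitem{DJ}
V. Dalmau and P. Jonsson. ``The complexity of counting homomorphisms seen from the other side''. In: \textit{Theoret. Comput. Sci.} 329 (2004), pp. 315--323.

\bibitem{DJMMUW}
V. Dujmovi\'c, G. Joret, P. Micek, P. Morin, T. Ueckerdt and D. R. Wood. ``Planar graphs have bounded queue-number''. In: \textit{J. ACM} 67.4 (2020).

\bibitem{DMW}
V. Dujmovi\'c, P. Morin and D. R. Wood. ``Layered separators in minor-closed graph classes with applications''. In: \textit{J. Combin. Theory Ser. B} 127 (2017), pp. 111--147.

\bibitem{DT}
Z. Dvo\v r\'ak and R. Thomas. \textit{List-coloring apex-minor-free graphs}. 2014. eprint: arXiv:1401.1399.

\bibitem{Eppstein}
D. Eppstein. ``Diameter and treewidth in minor-closed graph families''. In: \textit{Algorithmica} 27 (2000), pp. 275--291.

\bibitem{FH}
F. V. Fomin and K. H\o ie. ``Pathwidth of cubic graphs and exact algorithms''. In: \textit{Inform. Process. Lett.} 97 (2006), pp. 191--196.

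\bibitem{GPV}
M. Goussarov, M. Polyak and O. Viro. ``Finite-type invariants of classical and virtual knots''. In: \textit{Topology} 39 (2000), pp. 1045--1068.

\bibitem{Grohe}
M. Grohe. ``The complexity of homomorphism and constraint satisfaction problems seen from the other side''. In: \textit{J. ACM} 54.1 (2007).

\bibitem{GM}
M. Grohe and D. Marx. ``On tree width, bramble size, and expansion''. In: \textit{J. Combin. Theory Ser. B} 99 (2009), pp. 218--228.

\bibitem{JVW}
F. Jaeger, D. L. Vertigan and D. J. A. Welsh. ``On the computational complexity of the Jones and Tutte polynomials''. In: \textit{Math. Proc. Cambridge Philos. Soc.} 108 (1990), pp. 35--53.

\bibitem{LM}
T. Q. T. Le and J. Murakami. ``The universal Vassiliev--Kontsevich invariant for framed oriented links''. In: \textit{Compositio Math.} 102 (1996), pp. 41--64.

\bibitem{Marx}
D. Marx. ``Can you beat treewidth?'' In: \textit{Theory Comput.} 6 (2010), pp. 85--112.

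\bibitem{Przytycki}
J. H. Przytycki. ``The first coefficient of Homflypt and Kauffman polynomials: Vertigan proof of polynomial complexity using dynamic programming''. In: \textit{Contemp. Math.} 689 (2017).

\bibitem{Zakorko}
P. E. Zakorko. ``Values of the $\mathfrak{sl}_2$ weight system at chord diagrams with complete intersection graphs''. In: \textit{Sb. Math.} 214.7 (2023), pp. 934--951.

\end{thebibliography}
\end{document}
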